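\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Distance sets below the Falconer threshold]{Sharp dimension estimates for distance sets below the Falconer threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\ge 37$ be odd. We prove that if a compact set $E\subset\R^d$ has Hausdorff dimension $\alpha$, where $\frac{d-1}{2}<\alpha\le \frac d2-\frac{15}{d-5}$, then its distance set has Hausdorff dimension at least $\frac{2\alpha-d+3}{3}$, and that this bound is attained. In the same range there are sets all of whose pinned distance sets have a strictly smaller dimension. So the pinned and unpinned problems have different answers. Both facts come from sharp estimates and examples for the distances between two sets.
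\end{abstract}

\maketitle

\section{Introduction}
This paper finds the smallest possible Hausdorff dimension of a distance set in a range of dimensions below Falconer's threshold $\frac d2$. We first state a sharp estimate for two sets (Theorems \ref{thm:main} and \ref{thm:eg}), and then apply it to a single set (Theorem \ref{thm:single}).

\subsection{Distances between two sets}
For compact sets $E,F\subset\R^d$, write
\[
\Delta(E,F)=\{|x-y|:x\in E,\ y\in F\},
\]
and put $\Delta(E)=\Delta(E,E)$ and $\Delta_y(E)=\Delta(E,\{y\})$. We consider exponents $\alpha,\beta>0$ such that
\begin{equation}\label{eq:range}
j:=\lceil\alpha\rceil,\quad k:=\lceil\beta\rceil,\quad j+k=d+1,\quad \gamma:=d-\alpha-\beta>0 .
\end{equation}
These conditions force $\gamma<1$ and $\alpha,\beta\notin\Z$. Let $\kappa=\min(j,k)$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:range}. If $E,F\subset\R^d$ are compact, $\dim_HE\ge\alpha$ and $\dim_HF\ge\beta$, then
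\[
\dim_H\Delta(E,F)\ge 1-\max\Big\{\frac{\gamma}{3},\ \frac{\gamma+5}{\kappa}\Big\}.
\]
In particular, $\dim_H\Delta(E,F)\ge1-\frac\gamma3$ whenever $\gamma(\kappa-3)\ge15$.
\end{theorem}

The exponent $1-\frac\gamma3$ is optimal, and it fails for pinned distances.

\begin{theorem}\label{thm:eg}
Assume \eqref{eq:range} and $\kappa\ge3$.

\noindent (a) There are compact sets $E,F\subset\R^d$ with $\dim_HE\ge\alpha$, $\dim_HF\ge\beta$ and $\dim_H\Delta(E,F)\le1-\frac\gamma3$. If $\alpha=\beta$, one can take $E=F$.

\noindent (b) If $\alpha=\beta$, there is a compact set $E\subset\R^d$ with $\dim_HE\ge\alpha$ such that $\dim_H\Delta_y(E)\le1-\frac\gamma2$ for every $y\in E$.
\end{theorem}

\subsection{Application to Falconer's distance set problem}
Falconer \cite{F85} asked how large $\Delta(E)$ must be in terms of $\dim_HE$. One part of the question is when $\Delta(E)$ has positive length. Falconer's sufficient condition $\dim_HE>\frac{d+1}{2}$ was improved in a long series of works, including \cite{Wo,Erd,DZ,GIOW}. Du, Ou, Ren and Zhang \cite{DORZ1,DORZ2} reached $\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$, with a pinned conclusion. A recent preprint of OpenAI \cite{OAI} obtains the conjectured threshold $\frac d2$ for $\Delta(E)$; see also \cite{BIY,ILLLR}.

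The other part of the question concerns sets below the threshold. Define
\[
\phi_d(\alpha)=\inf_E\dim_H\Delta(E),\qquad \phi^{\rm pin}_d(\alpha)=\inf_E\,\sup_{y\in E}\dim_H\Delta_y(E),
\]
where $E$ ranges over compact subsets of $\R^d$ with $\dim_HE\ge\alpha$. For $\alpha<\frac d2$ and $d\ge 3$, the following bounds are known:
\[
\begin{cases}
\phi_d(\alpha)\le\frac{2\alpha}{d}, & \text{(lattice examples, Falconer \cite{F85})}\\[2pt]
\phi_d(\alpha)\ge\alpha-\frac{d-1}{2}, & \text{(Falconer \cite{F85})}\\[2pt]
\phi^{\rm pin}_d(\alpha)\ge\frac{2d+1}{d+1}\alpha-(d-1), & \text{(Du--Ou--Ren--Zhang \cite{DORZ1})}.
\end{cases}
\]
Both lower bounds are less than $\frac{d+2}{2d+2}$. Related results cover sets of equal Hausdorff and packing dimension \cite{SW}, the dimensions $d=3,4$ \cite{CS}, and the plane (see \cite{IY} and its references). We are not aware of a published result that gives the value of $\phi_d(\alpha)$ at a point where $0<\phi_d(\alpha)<1$.

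\begin{theorem}\label{thm:single}
Let $d\ge37$ be odd and $\frac{d-1}{2}<\alpha\le\frac d2-\frac{15}{d-5}$. Then
\[
\phi_d(\alpha)=\frac{2\alpha-d+3}{3},\qquad\text{while}\qquad \phi_d^{\rm pin}(\alpha)\le\frac{2\alpha-d+2}{2}<\phi_d(\alpha).
\]
\end{theorem}

This is the case $\alpha=\beta$, $\kappa=\frac{d+1}2$ of Theorems \ref{thm:main} and \ref{thm:eg}. Throughout this range $\phi_d(\alpha)>\frac23$. Also $\phi_d(\alpha)<\frac{2\alpha}{d}$, so lattices are not extremal.

Our starting point is the idea in \cite{DORZ2} that concentration near a plane and non-concentration each give a gain, and that the two gains can be traded against each other. We use no decoupling. At coarse scales, where both sets look flat, the distance problem becomes a bilinear problem for two sets that are each one dimension larger. There we use the Furstenberg estimate of Ren and Wang \cite{RW}. It gives a factor $2$, which becomes $3$ because a small distance set forces many directions. At fine scales one of the sets is no longer flat, and Ren's radial projection theorem \cite{Ren} lets us use $\kappa$ pins at once. The delicate point is to join the two ranges without loss.

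Several ingredients have precedents. The planar case of Proposition \ref{prop:proj} is a form of the two-ends Furstenberg estimate of Wang and Wu \cite{WW}; we include a short derivation from \cite{RW}. Reductions to the plane by generic slices and projections appear in Cs\"ornyei--Stull \cite{CS}; see also \cite{CCL}. Lemma \ref{lem:L2} is Falconer's exceptional set argument \cite{F82}. Iterated radial projections, building on \cite{OSW,Ren}, are used in \cite{BOZ,SHD}. Lifting distances to the paraboloid is standard; see for instance \cite{CSWZ}. Our examples combine Lenz's orthogonal spheres \cite{Er} with the Elekes grid \cite{El}.

\begin{remark}
(i). Theorem \ref{thm:single} does not determine $\phi_d$ for small $d$, for even $d$, for $\alpha\le\frac{d-1}2$, or in an interval of length $\frac{15}{d-5}$ below $\frac d2$. We have not optimized the constant $15$.

(ii). We do not settle the pinned version of Falconer's conjecture above $\frac d2$. Theorem \ref{thm:single} does show that no general argument can convert dimension bounds for $\Delta(E)$ into the same bounds for pinned distance sets.
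\end{remark}

\subsection*{Outline}
Section \ref{sec:proj} contains two projection estimates. The examples of Theorem \ref{thm:eg} are constructed in Section \ref{sec:eg}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}.

\subsection*{Notations}
The implicit constant in $A\lesssim B$ does not depend on the scale. We work along a sequence of scales tending to $0$, denoted by $r$ or $\delta$, and pass to subsequences freely. We write $A\lessapprox B$ if $A\le r^{-o(1)}B$, uniformly in the variables involved. Whenever $r$ and $\delta$ both occur as scales of the problem, $r$ is a fixed power of $\delta$.

Measures have mass at most $1$ and live in a fixed bounded set. A measure of mass $\lessapprox1$ is tacitly renormalized. We write $B_\rho$ for any ball of radius $\rho$, $|A|_r$ for the $r$-covering number of $A$, and $P_V$ for the orthogonal projection onto $V$.

\section{Projection estimates}\label{sec:proj}

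\subsection{Pigeonholing}
We use the following standard regularization.

\begin{lemma}\label{lem:pig}
Let $(\lambda\times\nu)(\G)\gtrapprox1$. Let $Q(\tau)$ be symmetric convex bodies, indexed by $\tau$ in a compact convex subset of $\R^2$, with
\[
B(0,r^C)\subset Q(\tau)\subset Cr^{-C|\tau-\tau'|}Q(\tau').
\]
They may also depend on the second coordinate $y$ of a pair $(z,y)$. Then there are a Lipschitz function $H$ and a subset of $\G$, of relative measure at least $\exp(-(\log\log\frac1r)^{5})$, on which
\[
\lambda(z+cQ(\tau))=r^{H(\tau)+o(1)}\qquad\text{for all $\tau$ and every fixed $c>0$.}
\]
\end{lemma}

\begin{proof}
If $Q\subset Q'$ are symmetric convex bodies, then covering by translates of $\frac12Q$ gives
\begin{equation}\label{eq:doubling}
\int\frac{\lambda(z+Q')}{\lambda(z+Q)}\,d\lambda(z)\lesssim\frac{|Q'|}{|Q|}.
\end{equation}
Take a grid of parameters with mesh $1/J$, where $J=\log\log\frac1r$. Consider the corresponding bodies and their dilates by $r^{\pm C'/J}$, with $C'$ large. By \eqref{eq:doubling} and Markov's inequality, we can discard a small part of $\G$ so that all these ratios of masses are $\lessapprox$ the ratios of volumes, and all masses exceed a fixed power of $r$. Now pigeonhole the dyadic size of each of the $O(J^2)$ masses, and apply the Arzel\`a--Ascoli theorem.
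\end{proof}

In particular, for each $y$ the remaining points $z$ are covered by $\lessapprox r^{-H(\tau)}$ translates of $Q(\tau)$. Each translate that contains such a point has measure $\lessapprox r^{H(\tau)}$.

\subsection{Unevenly distributed directions}
Let $\lambda$ be a measure on $\R^n$ and $\nu$ a measure on $S^{n-1}$. We call $(\lambda,\nu)$ \textbf{$\sigma$-compressed} at scale $r$ if there are sets $A_\theta\subset\R$ with $|A_\theta|_r\lessapprox r^{-\sigma}$ such that
\[
\G=\{(z,\theta):\theta\cdot z\in A_\theta\}\quad\text{satisfies}\quad(\lambda\times\nu)(\G)\gtrapprox1 .
\]
If several sets are attached to one direction, we keep the one that captures the most mass. Moving points and directions by $O(r)$ does not affect the property.

\begin{prop}\label{prop:proj}
Let $1\le j\le n-1$, $n-j<a<n-j+1$, $j-1<b\le n-a$ and $\Gamma\ge0$. Suppose that for $r\le\rho\le1$,
\[
\lambda(B_\rho)\lessapprox\rho^a,\qquad\nu(B_\rho)\lessapprox\min\{\rho^b,\ r^{-\Gamma}\rho^{n-a}\}.
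\]
If $(\lambda,\nu)$ is $\sigma$-compressed at scale $r$, then $\sigma\ge1-\frac\Gamma2$.
\end{prop}

Recall that $P$ is an $(r,t,C)$-set if $|P\cap B_\rho|_r\le C\rho^t|P|_r$ for $r\le\rho\le1$.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{thm:RW}
Given $s\in(0,1]$, $t\in(0,2]$ and $\eps>0$, there is $\eps'>0$ such that the following holds for small dyadic $r$. Let $P$ be an $(r,t,r^{-\eps'})$-set of $r$-squares in $[0,1]^2$. For each $p\in P$, let $\mathbb T(p)$ be an $(r,s,r^{-\eps'})$-set of $\sim M$ dyadic $r$-tubes meeting $p$. Then $\bigcup_p\mathbb T(p)$ has $\gtrsim r^{-\min\{t,\frac{s+t}2,1\}+\eps}M$ elements.
\end{theorem}

\begin{lemma}\label{lem:RW}
Let $n=2$, $1<t<2$, $0<s\le2-t$ and $e\ge0$. Suppose that $\lambda(B_\rho)\lessapprox r^{-e}\rho^t$ and $\nu(B_\rho)\lessapprox\rho^s$ for $r\le\rho\le1$. If $(\lambda,\nu)$ is $\sigma$-compressed, then $\sigma\ge\frac{s+t}2-e$.
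\end{lemma}

\begin{proof}
First let $e=0$. Use one set $A_\theta$ for each $r$-arc of directions. Pigeonhole so that the relevant $r$-squares have comparable masses, and so do the relevant arcs. Let $\Theta$ be the family of these arcs. We obtain an $(r,t,r^{-o(1)})$-set of squares, each meeting an $(r,s,r^{-o(1)})$-set of $\gtrapprox|\Theta|$ tubes. There are $\lessapprox r^{-\sigma}|\Theta|$ tubes in total, so Theorem \ref{thm:RW} gives the claim.

In general, replace $\lambda$ by the average of $\lceil r^{-e}\rceil$ independent random translates of it, with translation vectors uniform in $[0,1]^2$. Each translate contributes $\lessapprox\rho^t$ to the mass of a given $B_\rho$, and the expected total is $\lesssim\rho^2$. By Chernoff's bound, some choice gives mass $\lessapprox\rho^t$ to all such balls. The new pair is $(\sigma+e)$-compressed, so the first case applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:proj}]
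We may assume that $\nu$ lives in a small cap.

\smallskip
\emph{Step 1: the plane.} Here $j=1$. Write $t=a$ and $s=b$. Parametrize the directions by $\theta\in[-1,1]$, with projections $\pi_\theta z=z_1+\theta z_2$. For $\tau,c\ge0$ with $\tau+c\le1$, let
\[
R_\theta(\tau,c)=\{z:|\pi_\theta z|\le r^{c+\tau},\ |z_2|\le r^c\}.
\]
By Lemma \ref{lem:pig} we may assume that, for $(z,\theta)\in\G$,
\[
\lambda(z+R_\theta(\tau,c))=r^{\Phi(\tau,c)+o(1)},\qquad\nu([\theta-r^\tau,\theta+r^\tau])=r^{q(\tau)+o(1)},
\]
and likewise for bounded dilates. Then $q(0)=0$ and $q(\tau)\ge\max\{s\tau,(2-t)\tau-\Gamma\}$. Put
\[
\Psi(\tau)=\min_{0\le c\le1-\tau}\big(\Phi(\tau,c)-tc\big).
\]
The hypotheses give $\Psi(0)\ge0$ and $\Psi(1)=\Phi(1,0)\le\sigma$.

\begin{claim}\label{claim:step}
Let $s\le s'\le2-t$. If $q(\tau+u)-q(\tau)\ge s'u$ for $0\le u\le\ell$, then $\Psi(\tau+\ell)\ge\Psi(\tau)+\frac{t+s'}2\ell$.
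\end{claim}

To prove the claim, fix $c\le1-\tau-\ell$ and let $e=\Phi(\tau,c)-tc-\Psi(\tau)\ge0$. Split the directions into intervals $I$ of length $r^\tau$, with centers $\theta_I$. For each $I$, tile the plane by translates $R$ of $R_{\theta_I}(\tau,c)$. At most $r^{-\Phi(\tau,c)-q(\tau)-o(1)}$ products $R\times I$ meet $\G$. So for one of them, $\G\cap(R\times I)$ has measure $\gtrapprox r^{\Phi(\tau,c)+q(\tau)}$.

Restrict $\lambda$ and $\nu$ to the two projections of this set, and divide them by $r^{\Phi(\tau,c)}$ and $r^{q(\tau)}$. Translate $R$ to the origin and rescale by
\[
z\mapsto(r^{-c-\tau}\pi_{\theta_I}z,\ r^{-c}z_2),\qquad\theta\mapsto r^{-\tau}(\theta-\theta_I).
\]
This takes projections to projections. Let $0\le u\le\ell$. Intervals of directions of length $r^u$ now have measure $\lessapprox r^{s'u}$. A ball of radius $r^u$ corresponds to a translate of $R_\theta(\tau,c+u)$, up to constants and for any $\theta\in I$. So its measure is
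\[
\lessapprox r^{\Phi(\tau,c+u)-\Phi(\tau,c)}\le r^{tu-e}.
\]

For fixed $\theta$, consider the intervals of length $r^{c+\tau+\ell}$ that meet the projection of $\{z\in R:(z,\theta)\in\G\}$. Each yields a translate of $R_\theta(\tau+\ell,c)$ of measure $r^{\Phi(\tau+\ell,c)+o(1)}$. These translates overlap boundedly and lie in a bounded dilate of $R$. So there are $\lessapprox r^{\Phi(\tau,c)-\Phi(\tau+\ell,c)}$ such intervals. Lemma \ref{lem:RW} at scale $r^\ell$ gives
\[
\Phi(\tau+\ell,c)-\Phi(\tau,c)\ge\tfrac{t+s'}2\ell-e.
\]
This says that $\Phi(\tau+\ell,c)-tc\ge\Psi(\tau)+\frac{t+s'}2\ell$, which proves the claim.

Now let $s_i=s+\frac iJ(2-t-s)$ for $0\le i\le J$. Choose minimizers $\tau_i$ of $q(\tau)-s_i\tau$ with $0=\tau_0\le\dots\le\tau_J$, and put $\tau_{J+1}=1$. The claim applies on $[\tau_i,\tau_{i+1}]$ with $s'=s_i$. For $i<J$ we also have $q(\tau_{i+1})-q(\tau_i)\le s_{i+1}(\tau_{i+1}-\tau_i)$. Summing,
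\[
2\sigma\ge2\Psi(1)\ge t+q(\tau_J)+(2-t)(1-\tau_J)-\tfrac1J\ge2-\Gamma-\tfrac1J .
\]
Let $J\to\infty$.

\smallskip
\emph{Step 2: induction on $n$.} Let $n\ge3$, let $v$ be uniform in $S^{n-1}$, and write $|x|_*=\max(|x|,r)$.

Suppose first that $j\ge2$. We slice $\nu$ and project $\lambda$. Let $\nu_v$ be $r^{-1}$ times the restriction of $\nu$ to $\{|\theta\cdot v|\le r\}$. Then $\mathbb E_v(\lambda\times\nu_v)(\G)\gtrapprox1$. For $b'\in\{b,n-a\}$,
\[
\mathbb E_v\iint|\theta-\theta'|_*^{1-b'}d\nu_v\,d\nu_v\lesssim\iint|\theta-\theta'|_*^{-b'}d\nu\,d\nu .
\]
The right side is $\lessapprox1$ for $b'=b$, and $\lessapprox r^{-\Gamma}$ for $b'=n-a$. Since $a<n-1$, also
\[
\mathbb E_v\iint|P_{v^\perp}(z-z')|_*^{-a}\,d\lambda\,d\lambda\lessapprox1 .
\]
By Markov's inequality, discard the pairs $(v,\theta)$ at which one of the two potentials of $\nu_v$ exceeds its bound by a suitable factor $r^{-o(1)}$. For the remaining $v$, the mass of $\nu_v$ is $\lessapprox1$. So we can next discard, in the same way, the pairs $(v,z)$ at which the projected potential is large. Fix $v$ for which the rest of $\G$ has $\lambda\times\nu_v$-measure $\gtrapprox1$.

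Project the remaining points to $v^\perp$, and move the remaining directions by $O(r)$ into $v^\perp$. The resulting pair is $\sigma$-compressed. The potential bounds give the hypotheses with parameters $(n-1,j-1,a,b-1,\Gamma)$.

Suppose now that $j=1$. We slice $\lambda$ and project $\nu$. Let $\lambda_{v,c}$ be $r^{-1}$ times the restriction of $\lambda$ to $\{|z\cdot v-c|\le r\}$, with $c$ uniform in a large interval. As above, its $(a-1)$-energy, truncated at scale $r$, has mean $\lessapprox1$. Let $\theta_v=P_{v^\perp}\theta/|P_{v^\perp}\theta|$. We have
\[
|\theta_v-\theta'_v|\ge|\theta\wedge\theta'|\,\dist(v,\operatorname{span}(\theta,\theta')).
\]
Hence $\mathbb E_v|\theta_v-\theta'_v|_*^{-b'}\lesssim|\theta-\theta'|_*^{-b'}$ for $0<b'<1$. Also $\mathbb E_v|P_{v^\perp}\theta|^{-1}\lesssim1$. On the slice,
\[
\theta\cdot z=|P_{v^\perp}\theta|\,\theta_v\cdot P_{v^\perp}z+c\,\theta\cdot v+O(r).
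\]
The same discarding argument gives a $\sigma$-compressed pair in $v^\perp$ with parameters $(n-1,1,a-1,b,\Gamma)$. In both cases the induction hypothesis finishes the proof.
\end{proof}

\subsection{An $L^2$ estimate}

\begin{lemma}\label{lem:L2}
Let $\lambda$ be a measure on $\R^N$ with $\lambda(B_r)\lessapprox r^a$. Let $\nu$ be a measure on a set of parameters $y$, with directions $\theta(y)\in S^{N-1}$ satisfying $\nu\{\theta(y)\in B_r\}\lessapprox r^b$. Let $A_y\subset\R$ satisfy $|A_y|_r\lessapprox r^{D-1}$. Suppose that for each small $\eps>0$ there is $c>0$ such that
\[
|A_y\cap I|_r\lessapprox r^{c-\eps}\qquad\text{for all intervals $I$ of length $r^{1-\eps}$.}
\]
If $(\lambda\times\nu)\{\theta(y)\cdot z\in A_y\}\gtrapprox1$, then $a+b+D\le N$.
\end{lemma}

\begin{proof}
Fix $\eps$ and let $\rho=r^{1-\eps}$. Summing Schwartz bumps over an $r$-net of $A_y$, we find $g_y\ge1_{A_y}$ with Fourier support in $[-\frac1r,\frac1r]$ and $\|g_y\|_2^2\lessapprox r^D$. Remove from $g_y$ a smooth low-frequency part. This leaves a real function $\tilde g_y$ with no frequencies in $[-\frac1\rho,\frac1\rho]$, and the part removed is $\lessapprox r^c$ pointwise.

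Let $\chi\ge0$ be a Schwartz function that is at least $1$ on the support of $\lambda$ and has Fourier support in the unit ball. Put
\[
F(z)=\int\chi(z)\,\tilde g_y(\theta(y)\cdot z)\,d\nu(y).
\]
Then $\int F\,d\lambda\gtrapprox1$. A given frequency lies in the Fourier support of the integrand only if $\theta(y)$ belongs to one of two caps of radius $O(\rho)$. These caps have measure $\lessapprox r^{b-N\eps}$. By Plancherel and Cauchy--Schwarz, $\|F\|_2^2\lessapprox r^{b+D-N\eps}$.

Since $\widehat F$ is supported in $B(0,2/r)$, we may mollify $\lambda$ at scale $r$ in the integral $\int F\,d\lambda$. The mollified measure has squared $L^2$ norm $\lessapprox r^{a-N}$. Therefore $1\lessapprox r^{a+b+D-N-N\eps}$. Let $\eps\to0$.
\end{proof}

\section{Sharp examples - Proof of Theorem \ref{thm:eg}}\label{sec:eg}
Write $\R^d=\R^{k-1}\times\R\times\R^{j-1}$. For $x=(u_0,a,v)$ in the $j$-plane $\{u=u_0\}$ and $y=(u,b,v_0)$ in the $k$-plane $\{v=v_0\}$,
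\begin{equation}\label{eq:lenz}
|x-y|^2=W+W'-2ab,
\end{equation}
where $W=|v-v_0|^2+a^2$ and $W'=|u-u_0|^2+b^2$. Away from $v=v_0$, we use $(a,W,\frac{v-v_0}{|v-v_0|})$ as coordinates on the first plane. We use the analogous coordinates on the second.

For $0<\tau<1$, \emph{$\tau$-squeezing} a coordinate means mapping each interval $[l\delta^\tau,(l+1)\delta^\tau)$, $l\in\Z$, affinely onto $[l\delta^\tau,l\delta^\tau+\delta)$. The image of Lebesgue measure gives mass $\lesssim\rho^\tau$ to every interval of length $\rho\le1$, uniformly in $\delta$.

\smallskip
\emph{The basic step.} Take compactly supported measures with bounded densities on the two planes. Delete an arbitrarily small amount of mass near $v=v_0$ and $u=u_0$ respectively. Then $\sigma_1$-squeeze $a$, $\sigma_2$-squeeze $b$, and $\sigma$-squeeze $W$. In case (a), also $\sigma$-squeeze $W'$. The exponents are
\begin{align*}
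&\text{(a)}\quad\sigma=1-\tfrac\gamma3,\quad\sigma_1=\alpha-j+2-\sigma,\quad\sigma_2=\beta-k+2-\sigma;\\
&\text{(b)}\quad\sigma=1-\tfrac\gamma2,\quad\sigma_1=\tfrac12,\quad\sigma_2=\beta-k+1 .
\end{align*}
In both cases $\sigma_1,\sigma_2>0$ and $\sigma_1+\sigma_2=\sigma$. The step has the following properties.
\begin{itemize}
\item The new measures have bounded densities on the same two planes, and points move by $o(1)$ as $\delta\to0$.
\item They give mass $\lesssim\rho^\alpha$ and $\lesssim\rho^\beta$ respectively to $\rho$-balls, uniformly in $\delta$. Indeed, $j-2+\sigma_1+\sigma=\alpha$. The second exponent is $k-2+\sigma_2+\sigma$ in case (a) and $k-1+\sigma_2$ in case (b).
\item By \eqref{eq:lenz}, in case (a) all squared distances between the two supports lie in $\delta^\sigma\Z+O(\delta)$. In case (b), those from a fixed $y$ lie in a translate of this set. So they are covered by $O(\delta^{-\sigma})$ intervals of length $\delta$.
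\end{itemize}

We use one more elementary fact. If measures converge weakly and give mass $\lesssim\rho^\alpha$ to $\rho$-balls uniformly, then their Riesz energies $I_{\alpha'}$ converge for every $\alpha'<\alpha$. Thus for small $\delta$ the basic step increases any finite list of such energies by as little as we like.

\smallskip
\emph{The construction for $\alpha=\beta$.} List the pairs $(A_i,B_i)$ of disjoint closed balls with rational centers and radii, so that each pair occurs infinitely often. We construct measures $\mu_i$ with bounded densities on $\R^d$, compactly supported in bounded open sets $O_i$. Start with any such probability measure $\mu_0$.

At stage $i$, choose disjoint balls $A'$ and $B'$ slightly larger than $A_i$ and $B_i$. On $A'$, round the coordinate $u$ to a fine grid. On $B'$, round $v$. These two parts of $\mu_{i-1}$ now have bounded densities on finitely many planes $\{u=u_0\}$ and $\{v=v_0\}$. They give mass $\lesssim\rho^k$ to $\rho$-balls uniformly in the grid, so the energies again change arbitrarily little.

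Apply the basic step to each pair of planes in turn. Choose each $\delta$ so small that the later displacements are negligible at all earlier scales. Finally, mollify at a still smaller scale to get $\mu_i$, and let $O_i$ be a very small neighborhood of its support. We can arrange the following.
\begin{itemize}
\item $\overline{O_i}\subset O_{i-1}$, and the mass lost is at most $2^{-i-1}$.
\item $I_{\alpha-1/l}(\mu_i)\le I_{\alpha-1/l}(\mu_{i-1})+2^{-i}$ for $1\le l\le i$.
\item In case (a), the squared distances between $O_i\cap A_i$ and $O_i\cap B_i$ are covered by intervals $I$ with $\sum|I|^{\sigma+1/i}\le2^{-i}$. In case (b), this holds for the squared distances from each $y\in O_i\cap B_i$ to $O_i\cap A_i$.
\end{itemize}

Let $E=\bigcap_i\overline{O_i}$. A weak limit of the $\mu_i$ is supported on $E$, has mass at least $\frac12$, and has finite $\alpha'$-energy for all $\alpha'<\alpha$. Hence $\dim_HE\ge\alpha$. Every pair of distinct points lies in some $A_i\times B_i$. So the last property gives $\dim_H\Delta(E)\le\sigma$ in case (a), and $\dim_H\Delta_y(E)\le\sigma$ for all $y\in E$ in case (b).

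For two sets in part (a), fix one pair of planes and repeat the basic step on it with rapidly decreasing $\delta$. The same limiting argument, applied to each of the two measures, produces $E$ and $F$. \qed

\section{Lower bounds for distance sets - Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Outline of the proof}
We may assume $\kappa\ge6$, since otherwise there is nothing to prove. Put $n=d+1$. After lowering $\alpha$ and $\beta$ slightly, Frostman's lemma gives probability measures $\mu$ on $E$ and $\nu$ on $F$ with $\mu(B_\rho)\lesssim\rho^\alpha$ and $\nu(B_\rho)\lesssim\rho^\beta$ for all $\rho$. Let $\sigma>\dim_H\Delta(E,F)$. Our goal is
\begin{equation}\label{eq:goal}
1-\sigma\le\max\Big\{\frac\gamma3,\frac{\gamma+5}\kappa\Big\}.
\end{equation}

Cover the squared distances by dyadic intervals and pigeonhole their lengths. Along a sequence $\delta\to0$ we obtain sets $A\subset\R$ with $|A|_\delta\lesssim\delta^{-\sigma}$ such that
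\[
\G=\{(x,y):|x-y|^2\in A\}
\]
has $\mu\times\nu$-measure $\gtrsim(\log\frac1\delta)^{-2}$. Mollify both measures at scale $\delta$ and enlarge $A$ by $O(\delta)$. The measures then also have densities $\lesssim\delta^{-d}$. Put $\omega=\exp(-\sqrt{\log(1/\delta)})$.

We first place each measure in an ellipsoid in which it is well spread.

\begin{prop}\label{prop:box}
Let $k-1<\beta<k<d$ and $p=d-k$. Suppose that $\nu$ has mass at least $\omega$, density $\lesssim\delta^{-d}$, and $\nu(B_\rho)\lesssim\rho^\beta$ for all $\rho$. Then there are a normalized restriction $\nu^\flat\lessapprox\nu$, a point $y_0$, and a symmetric matrix $L$ with eigenvalues in $[\delta^C,C]$, such that $\nu^\flat$ lives on $y_0+L(B(0,1))$ and the following holds.

Let $\theta(y)=(1,L^{-1}(y-y_0))\in\R^{n}$. Given $y_1,\dots,y_p$, let $\bar\theta(y)$ be the unit vector along the component of $\theta(y)$ orthogonal to $\theta(y_1),\dots,\theta(y_p)$. For $r\in[\delta,1]$, call $(y_1,\dots,y_p,y)$ \textbf{$r$-thin} if
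\[
|\theta(y_1)\wedge\dots\wedge\theta(y_p)\wedge\theta(y)|\gtrapprox1,\qquad
\nu^\flat\{\tilde y:|\bar\theta(\tilde y)-\bar\theta(y)|\le r\}\lessapprox r^\beta .
\]
Whenever $\nu^\flat(Y)\ge\omega$, the $r$-thin tuples in $Y^{p+1}$ have $(\nu^\flat)^{p+1}$-measure $\gtrapprox1$. Here all factors $\delta^{o(1)}$ are independent of $Y$ and $r$.
\end{prop}

Apply this first to $\mu$, restricted to the points $x$ whose section of $\G$ has $\nu$-measure $\gtrsim(\log\frac1\delta)^{-2}$. Then apply it to $\nu$, restricted to the points $y$ whose section has $\mu^\flat$-measure $\gtrsim(\log\frac1\delta)^{-2}$. Rename the resulting probability measures $\mu$ and $\nu$. They satisfy the ball conditions with $\lessapprox$ in place of $\lesssim$, and still $(\mu\times\nu)(\G)\gtrsim(\log\frac1\delta)^{-2}$.

Let $x_0,y_0$ be the centers of the two ellipsoids, and let
\[
\delta^{\xi_1}\ge\dots\ge\delta^{\xi_d},\qquad\delta^{\eta_1}\ge\dots\ge\delta^{\eta_d}
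\]
be their semi-axes. We may assume that all exponents converge, and we identify them with their limits. Since \eqref{eq:goal} is symmetric in the two sets, we may also assume $\eta_{d-3}\le\xi_{d-3}$. Set
\[
\eta=\min(1,\eta_{d-3}).
\]
At scales coarser than $\delta^\eta$, both measures have at least four negligible directions. From now on $L$ is the matrix belonging to $\nu$.

\smallskip
\emph{The distance set.} Apply Lemma \ref{lem:pig} to the distribution of $|x-y|^2$, and shrink $A$ and $\G$ accordingly. We get a nondecreasing function $h$ on $[0,1]$, which is $1$-Lipschitz by \eqref{eq:doubling}, with $h(0)=0$, $h(1)\le\sigma$, and
\begin{equation}\label{eq:h}
|A\cap I|_{\delta^{T}}\lessapprox\delta^{h(t)-h(T)}\qquad\text{whenever }|I|\lessapprox\delta^t,\ t\le T.
\end{equation}
The function $D(t)=t-h(t)$ is continuous and nondecreasing, and $D(1)\ge1-\sigma$. Call $T>0$ a \textbf{deficit scale} if $D(t)<D(T)$ for all $t<T$.

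\smallskip
\emph{Lifting.} Put $x'=x-x_0$, $y'=y-y_0$, $w=|x-y_0|^2-|x_0-y_0|^2$ and $w'=|y-x_0|^2$. Then
\begin{equation}\label{eq:lift}
|x-y|^2=w+w'-2x'\cdot y'.
\end{equation}
We regard $\mu$ as a measure on the points $z=(w,x')\in\R^n$, and $\nu$ as a measure on the points $(w',y')$. For any $2$-plane $V\subset\R^d$ and $\rho\le1$,
\begin{equation}\label{eq:annulus}
\mu\{(w,P_{V^\perp}x')\in B_\rho\}\lessapprox\rho^{\alpha-1},\qquad\nu\{(w',P_{V^\perp}y')\in B_\rho\}\lessapprox\rho^{\beta-1}.
\end{equation}
Indeed, the component in $V$ is confined to an annulus or disc of area $O(\rho)$, which is covered by $O(1/\rho)$ discs of radius $\rho$.

\smallskip
\emph{Thickening.} Let $U$ be a $2$-plane in the span of the four shortest axes of the ellipsoid of $\mu$. Thus $|P_Ux'|\lessapprox\delta^\eta$. Choose orthonormal coordinates in which
\[
|Lv|^2+|P_Uv|^2=\sum_{i=1}^d\delta^{2\zeta_i}v_i^2,\qquad\zeta_1\le\dots\le\zeta_d.
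\]
In the limit $\zeta_i\ge0$. The span of the four shortest axes of $L$ meets $U^\perp$ in dimension at least $2$. So the min-max principle gives
\begin{equation}\label{eq:zeta}
\zeta_{d-3}\le\eta_{d-3},\qquad\zeta_{d-1},\zeta_d\ge\eta.
\end{equation}
For $0\le T\le1$ define the box
\[
Q_T=\{(w,v):|w|\le\delta^T,\ |v_i|\le\min(1,\delta^{T-\zeta_i})\text{ for all }i\}.
\]
Adding an element of $Q_T$ to $z$ changes \eqref{eq:lift} by $\lessapprox\delta^T$.

Apply Lemma \ref{lem:pig} to $\mu$ and the bodies $Q_T+B(0,\delta^t)$, $t\le T$, and restrict $\mu$ to the remaining set $Z$. After both uses of the lemma we still have $(\mu\times\nu)(\G)\ge\omega^{1/2}$. Define $f_T(t)$ by
\[
|Z+Q_T|_{\delta^t}=\delta^{-f_T(t)+o(1)}.
\]
Let $\mu_T$ be the convolution of $\mu$ with the uniform probability measure on $Q_T$. Then
\begin{equation}\label{eq:profile}
\mu_T(B_{\delta^t})\lessapprox\delta^{f_T(t)},\qquad t\le T.
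\end{equation}
To see this, let $Q=Q_T+B(0,\delta^t)$, and let $N$ be the number of translates of $Q$ needed to cover $Z$. Each translate has $\mu$-measure $\lessapprox1/N$. So the left side of \eqref{eq:profile} is $\lessapprox\delta^{nt}/(N|Q|)$, while $|Z+Q_T|_{\delta^t}\lesssim N|Q|\delta^{-nt}$.

Define
\[
g_T(t)=(n-\beta)t-f_T(t).
\]
It is nondecreasing in $T$, because the boxes $Q_T$ shrink. By \eqref{eq:zeta}, $Q_\eta$ contains a square of side $\gtrapprox1$ in the last two coordinates. Hence \eqref{eq:annulus} gives
\begin{equation}\label{eq:gain}
f_\eta(t)\ge(\alpha+1)t,\qquad g_\eta(t)\le\gamma t\qquad(t\le\eta).
\end{equation}

\begin{lemma}\label{lem:mono}
If $t<T'\le T$ and $T'$ is a deficit scale, then
\[
g_T(T')-g_T(t)\ge D(T')-D(t).
\]
\end{lemma}

\begin{proof}
For a set of pairs of $\mu_T\times\nu$-measure $\gtrapprox1$, the value \eqref{eq:lift} lies within $\delta^{T-o(1)}$ of $A$. Some $\delta^t$-cube carries $\gtrapprox\delta^{f_T(t)}$ of this measure. Restrict $\mu_T$ to it, divide by $\delta^{f_T(t)}$, and rescale the cube to unit size.

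Apply Lemma \ref{lem:L2} with $r=\delta^{T'-t}$ and directions along $(1,-2y')$. The sets $A_y$ are rescaled pieces of a neighborhood of $A-w'$. By \eqref{eq:h} they are sparse in short intervals, since $T'$ is a deficit scale. We obtain
\[
f_T(T')-f_T(t)+\beta(T'-t)+D(T')-D(t)\le n(T'-t).\qedhere
\]
\end{proof}

Let $T_0=\min\{t:D(t)=D(\eta)\}$. This is either $0$ or a deficit scale. Put $M=g_\eta(T_0)$, so that $M\le\gamma\eta$ by \eqref{eq:gain}. The theorem rests on two estimates.

\begin{prop}\label{prop:coarse}
$3D(\eta)\le M$.
\end{prop}

\begin{prop}\label{prop:fine}
$\kappa\,(D(1)-D(\eta))\le\gamma\eta-M+(\gamma+5)(1-\eta)$.
\end{prop}

The same number $M$ appears in both, with opposite signs. Since $\kappa\ge3$ and $M\le\gamma\eta$, they give
\[
1-\sigma\le D(1)\le\frac\gamma3\,\eta+\frac{\gamma+5}\kappa(1-\eta).
\]
This implies \eqref{eq:goal}. It remains to prove Propositions \ref{prop:box}, \ref{prop:coarse} and \ref{prop:fine}.

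\subsection{Thin tuples via the radial projection theorem}
We use the following case of \cite[Theorem 1.13]{Ren}, in which the parameter $\eps$ of that theorem equals $1$ and there are no concentrated plates.

\begin{theorem}\label{thm:Ren}
Let $1\le k<m$ and $k-1<b'<b\le k$. There is $N$ with the following property. Let $\nu_1,\nu_2$ be measures on the unit ball of $\R^m$ with $\sim1$-separated supports and $\nu_i(B_\rho)\lesssim\rho^b$ for all $\rho$. Let $K$ be large and $r_0\le1$. Suppose that the $r_0$-neighborhood of every $k$-plane has $(\nu_1+\nu_2)$-measure less than $1/K$. Then there is a set $\mathcal B$ with $(\nu_1\times\nu_2)(\mathcal B)\lesssim1/K$ such that
\[
\nu_2\{y\in T:(x,y)\notin\mathcal B\}\lesssim(K/r_0)^N\rho^{b'}
\]
for every $x$ in the support of $\nu_1$ and every $\rho$-tube $T$ through $x$.
\end{theorem}

Fix $\eps>0$. For $\Lambda\ge2$, call a measure on a sphere \textbf{$(\Lambda,b)$-good} if its mass is at least $1/\Lambda$ and, for all $\rho$, it gives mass at most $\Lambda\rho^b$ to $\rho$-balls and at most $\Lambda\rho^\eps$ to $\rho$-neighborhoods of great hyperspheres.

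\begin{lemma}\label{lem:onestep}
Let $k<m$ and $k-1<b'<b\le k$, and let $\lambda$ be $(\Lambda,b)$-good on $S^m$. For a set of $\theta_1$ of measure at least $\Lambda^{-C}$, there is a set $Y(\theta_1)$ on which $|\theta_1\wedge\theta|\ge\Lambda^{-C}$, and such that the image of $\lambda|_{Y(\theta_1)}$ under
\[
\theta\mapsto P_{\theta_1^\perp}\theta/|P_{\theta_1^\perp}\theta|
\]
is $(\Lambda^C,b')$-good. Here $C$ depends only on $m,b,b',\eps$.
\end{lemma}

\begin{proof}
Fix $b''\in(b',b)$. Choose a cap $B$ of radius $\rho\le\frac1{10}$ that maximizes $\lambda(B)\rho^{-b''}$ up to a factor $2$. Then $\rho$ and $\lambda(B)$ are at least $\Lambda^{-C}$. Map $B$ into the unit ball of $\R^m$ by central projection and a dilation, and normalize the measure. Great circles become lines.

By maximality, the new measure gives mass $\lesssim s^{b''}$ to $s$-balls, with a constant independent of $\Lambda$. So it has two $\sim1$-separated pieces $\nu_1,\nu_2$ of mass $\sim1$. It gives mass at most $\Lambda^Cs^\eps$ to $s$-neighborhoods of hyperplanes. Apply Theorem \ref{thm:Ren} with $K$ a large constant and $r_0$ a large negative power of $\Lambda$.

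For a set of $\theta_1$ of $\nu_1$-measure $\sim1$, the points $\theta$ of the second piece with $(\theta_1,\theta)\notin\mathcal B$ have $\nu_2$-measure $\sim1$. Let $Y(\theta_1)$ be the set of these points. The tube bound gives the ball condition for the image measure. The condition on hyperspheres is inherited, because $|e\cdot\theta|\le|e\cdot P_{\theta_1^\perp}\theta|/|P_{\theta_1^\perp}\theta|$ for $e\perp\theta_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
Fix a small $\eps>0$ and let $b=\beta-\sqrt\eps$. The quantity
\[
\nu(K)\,(\diam K)^{-b}\,|K|^{-\eps}
\]
is bounded over convex bodies $K$ in a fixed large ball, by the density bound. Choose $K$ that attains at least half of the supremum. Then $\nu(K)\gtrsim\omega(\diam K)^b|K|^\eps$. Comparing this with $\nu(K)\lesssim\delta^{-d}|K|$ gives $|K|\ge\delta^C$, with $C$ independent of $\eps$. Comparing it with $\nu(K)\lesssim(\diam K)^\beta$ then gives $\diam K\ge\delta^{C\sqrt\eps}$. Hence $\nu(K)\ge\delta^{C\sqrt\eps}$.

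Let $\nu^\flat$ be the normalized restriction to $K$, and let $y_0+L(B(0,1))$ be the ellipsoid of least volume containing $K$. In the coordinates $L^{-1}(y-y_0)$, compare $K$ with its intersections with balls and slabs. The choice of $K$ shows that $\nu^\flat$ gives mass $\lesssim\rho^b$ to $\rho$-balls and $\lesssim\rho^\eps$ to slabs of width $\rho$.

If $\nu^\flat(Y)\ge\omega$, the image of $\nu^\flat|_Y$ under $\theta/|\theta|$ is therefore $(C/\omega,b)$-good on $S^d$. Apply Lemma \ref{lem:onestep} $p$ times, on $S^d,\dots,S^{k+1}$, lowering the exponent to $\beta-2\sqrt\eps$ in total. All losses are powers of $\omega$, hence $\delta^{o(1)}$ for fixed $\eps$. For a set of $(y_1,\dots,y_p)\in Y^p$ of measure $\gtrapprox1$, we obtain $Y'\subset Y$ with $\nu^\flat(Y')\gtrapprox1$. On $Y'$ the wedge product is $\gtrapprox1$, and
\[
\nu^\flat\{y\in Y':\bar\theta(y)\in B_\rho\}\lessapprox\rho^{\beta-2\sqrt\eps}.
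\]

The directions whose $r$-ball has $\bar\theta_*\nu^\flat$-measure more than $\delta^{-3\sqrt\eps}r^\beta$ are covered by $\delta^{3\sqrt\eps}r^{-\beta}$ balls of radius $2r$. They account for $\lessapprox\delta^{\sqrt\eps}$ of the measure of $Y'$, and we discard them. This proves the proposition with losses $\delta^{C\sqrt\eps}$. Now let $\eps$ tend to $0$ sufficiently slowly with $\delta$.
\end{proof}

\subsection{The coarse scales via the Furstenberg estimate}

\begin{proof}[Proof of Proposition \ref{prop:coarse}]
We may assume $T_0>0$. We thicken both measures. Let $\nu^+$ be the convolution of $\nu$ with the uniform probability measure on the unit disc of $\{0\}\times U$. By \eqref{eq:annulus},
\[
\nu^+(B_\rho)\lessapprox\rho^{\beta+1}.
\]
The two thickenings are compatible. If $v$ is the $\R^d$-component of an element of $Q_\eta$, and $u\in U$ has $|u|\le1$, then
\[
|(x'+v)\cdot(y'+u)-x'\cdot y'|\le|v\cdot y'|+|x'\cdot u|+|v\cdot u|\lessapprox\delta^\eta .
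\]
So there is a set $\G^+$ of $\mu_\eta\times\nu^+$-measure $\gtrapprox1$ on which $w+w'-2x'\cdot y'$ lies within $\delta^{\eta-o(1)}$ of $A$.

Next we show that the $x'$-marginal of $\mu_\eta$ is spread out. Fix $t\le T_0$, a point $(w',y')$, and a $\delta^t$-cube of values of $x'$. For pairs in $\G^+$, the coordinate $w$ then lies in $\lessapprox\delta^{-h(t)}$ intervals of length $\delta^t$, by \eqref{eq:h}. By \eqref{eq:profile}, the corresponding points have $\mu_\eta$-measure $\lessapprox\delta^{f_\eta(t)-h(t)}$.

At most $\delta^{\eps+h(t)-f_\eta(t)}$ of these cubes have marginal measure above $\delta^{f_\eta(t)-h(t)-\eps}$. Together they carry $\lessapprox\delta^\eps$ of $\G^+$. Remove them for $t$ in a grid, and let $\eps$ and the mesh of the grid tend to $0$ slowly. Let $\vartheta$ be the distribution of the unit vector along $(1,-2x')$ under the remaining part of $\mu_\eta$. Then
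\[
\vartheta(B_{\delta^t})\lessapprox\delta^{f_\eta(t)-h(t)},\qquad0\le t\le T_0 .
\]

Put $a=\beta+1$. By \eqref{eq:gain}, $f_\eta(t)-h(t)\ge\alpha t$. By Lemma \ref{lem:mono},
\[
f_\eta(t)-h(t)=(n-a)t-\big(g_\eta(t)-D(t)\big)\ge(n-a)t-\big(M-D(T_0)\big).
\]
Taking $t=0$ shows that $M\ge D(T_0)$.

The pair $(\nu^+,\vartheta)$ is $\frac{h(T_0)}{T_0}$-compressed at scale $r=\delta^{T_0}$, since $(1,-2x')\cdot(w',y')$ is close to $A-w$ on $\G^+$. By \eqref{eq:range}, $n-j<a<n-j+1$ and $j-1<\alpha\le n-a$. So Proposition \ref{prop:proj} applies with $b=\alpha$ and $\Gamma=(M-D(T_0))/T_0$. It gives
\[
2D(T_0)\le M-D(T_0).
\]
Since $D(T_0)=D(\eta)$, the proof is complete.
\end{proof}

\subsection{The fine scales via several pins}

\begin{proof}[Proof of Proposition \ref{prop:fine}]
We may assume $D(1)>D(\eta)$, so that $\eta=\eta_{d-3}<1$. Fix a small $\eps>0$. Let $T_1$ and $T_2$ be the first times at which $D$ equals $D(\eta)+\eps$ and $D(1)$ respectively. Both are deficit scales, and $\eta<T_1<T_2$. Put
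\[
\ell=T_2-T_1,\qquad r=\delta^\ell,\qquad\mathcal D=D(T_2)-D(T_1),\qquad p=d-k .
\]

\emph{Step 1: a heavy box.} Lemma \ref{lem:mono} and monotonicity in $T$ give
\[
g_{T_1}(T_1)\ge g_{T_1}(T_0)\ge g_\eta(T_0)=M.
\]
The box $Q_{T_1}$ has volume comparable to $\delta^{nT_1}\prod_i\delta^{-\min(T_1,\zeta_i)}$. Hence $Z$ meets $\lessapprox\delta^{-H_1}$ members of a tiling by translates of $Q_{T_1}$, where
\[
H_1=(n-\beta)T_1-M-\sum_{i=1}^d\min(T_1,\zeta_i).
\]
Choose a member $Q$ with $\mu(Q)\gtrapprox\delta^{H_1}$ over which $\G$ has relative measure $\gtrsim\omega^{1/2}$. Translate $Q$ to the origin and apply the map
\[
(w,x')\mapsto\delta^{-T_1}(w,-2Lx').
\]
Let $\lambda$ be the image of the normalized restriction of $\mu$ to $Q$, and write $z$ for its points. By \eqref{eq:lift}, the pairs in $\G$ satisfy $\theta(y)\cdot z\in A_y$, where $A_y$ is a rescaled piece of $A$ and $\theta(y)$ is as in Proposition \ref{prop:box}. By \eqref{eq:h}, $|A_y|_r\lessapprox\delta^{\mathcal D-\ell}$. The sets $A_y$ are sparse in the sense of Lemma \ref{lem:L2}, because $T_2$ is a deficit scale.

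\smallskip
\emph{Step 2: the mass of an $r$-ball.} Subdivide a translate of $Q_{T_2}$ into pieces of side $\delta^{T_2}$ in all but the last two coordinates. By \eqref{eq:annulus}, its $\mu$-measure is $\lessapprox\delta^{H_2}$, where
\[
H_2=(\alpha-1)T_2-\sum_{i=1}^{d-2}\min(T_2,\zeta_i).
\]
The preimage of an $r$-ball determines $w$ and $Lx'$ up to $O(\delta^{T_2})$. On the support of $\mu$, the vector $P_Ux'$ ranges over a disc of radius $\lessapprox\delta^\eta$. So the relevant part of the preimage is covered by $\lessapprox\delta^{-2(T_2-\eta)}$ translates of $Q_{T_2}$. Thus
\[
\lambda(B_r)\lessapprox\delta^{H},\qquad H=H_2-H_1-2(T_2-\eta).
\]
By \eqref{eq:zeta}, the terms with $i\le d-3$ cancel in $H_2-H_1$. The term $i=d-2$ costs at most $\ell$, and the last two terms contribute at least $2\eta$. Therefore
\begin{equation}\label{eq:H}
H\ge(\alpha-1)T_2-(n-\beta)T_1+M+2\eta-\ell-2(T_2-\eta).
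\end{equation}

\emph{Step 3: fixing $p$ distances.} For a set of $z$ of $\lambda$-measure $\gtrapprox1$, the set $\{y:\theta(y)\cdot z\in A_y\}$ has $\nu$-measure at least $\omega$. Apply Proposition \ref{prop:box} to each of these sets, and use Fubini's theorem. We find $y_1,\dots,y_p$ such that the pairs $(z,y)$ satisfying
\begin{equation}\label{eq:pairs}
\begin{gathered}
\theta(y_i)\cdot z\in A_{y_i}\ \ (1\le i\le p),\qquad\theta(y)\cdot z\in A_y,\\
(y_1,\dots,y_p,y)\text{ is $r$-thin}
\end{gathered}
\end{equation}
have $\lambda\times\nu$-measure $\gtrapprox1$.

Partition $\R^n$ into slices by prescribing each $\theta(y_i)\cdot z$ to within an interval of length $r$. Only $\lessapprox\delta^{-p(\ell-\mathcal D)}$ slices are relevant. So some slice $S$ has $\lambda(S)\gtrapprox\delta^{p(\ell-\mathcal D)}$, and the pairs \eqref{eq:pairs} have relative measure $\gtrapprox1$ in it.

Let $W$ be the orthogonal complement of $\theta(y_1),\dots,\theta(y_p)$, which has dimension $n-p$. By the bound on the wedge product, $S$ lies within $r\delta^{-o(1)}$ of a translate of $W$, and $|P_W\theta(y)|\gtrapprox1$. Project the normalized restriction of $\lambda$ to $S$ onto $W$. The image gives mass $\lessapprox\delta^{H-p(\ell-\mathcal D)}$ to $r$-balls.

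For the pairs \eqref{eq:pairs}, the number $\bar\theta(y)\cdot P_Wz$ lies in a $\delta^{-o(1)}r$-neighborhood of an affine image of $A_y$, with dilation factor $\delta^{o(1)}$. By thinness, the relevant $y$ with $\bar\theta(y)$ in a given $r$-ball have measure $\lessapprox r^\beta$. Lemma \ref{lem:L2} in $W$ now gives
\[
H-p(\ell-\mathcal D)+\beta\ell+\mathcal D\le(n-p)\ell .
\]
Combining this with \eqref{eq:H} and $n-\beta-\alpha+1=\gamma+2$, we get
\begin{align*}
(p+1)\mathcal D\le(n-\beta)\ell-H&\le(\gamma+2)T_2-2\eta-M+\ell+2(T_2-\eta)\\
&\le\gamma\eta-M+(\gamma+5)(1-\eta).
\end{align*}
Finally, $p+1=j\ge\kappa$ and $\mathcal D=D(1)-D(\eta)-\eps$. Letting $\eps\to0$ proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\end{document}
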